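\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{a4wide}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\pp}{\mathbf{p}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\GL}{\mathrm{GL}^+(2,\R)}
\newcommand{\Ann}{\mathrm{Ann}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Vmax}{V_{\max}}
\newcommand{\strate}{\Omega^d\Mcal_{0,n}(\kappa)}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

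\begin{document}

\title[Orbit closures of generic rational polygons]{Orbit closures of generic rational polygons and of $d$-differentials on the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix any rational angles for a polygon with at least eight sides. We prove that the unfolding of almost every polygon with these angles has the largest possible $\GL$-orbit closure. This closure is a connected component of a stratum of Abelian differentials if the common denominator $d$ of the angles is odd, and the locus of double covers of a component of a stratum of quadratic differentials if $d$ is even. The same holds for the canonical cover of almost every finite area $d$-differential on the sphere with at least eight singularities, none of order divisible by $d$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Rational polygons and $d$-differentials on the sphere}
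Let $\theta=(\theta_1,\dots,\theta_n)$ be a vector of positive rational numbers with sum $n-2$, none of which is an integer. Write $d_i$ for the denominator of $\theta_i$, and put
$$
d=\mathrm{lcm}(d_1,\dots,d_n),\qquad \kappa=(d\theta_1-d,\dots,d\theta_n-d).
$$
The stratum $\strate$ consists of the differentials $q=c\prod_i(z-z_i)^{d\theta_i-d}\,dz^d$ on the Riemann sphere. They define flat metrics with cone angles $2\pi\theta_1,\dots,2\pi\theta_n$. Among these metrics are the doubles of the polygons with angles $\pi\theta_1,\dots,\pi\theta_n$.

Nguyen \cite{Ng} extended the finiteness theorem of Masur and Veech to all $d$: every projectivized stratum of finite area $d$-differentials has a canonical finite measure. One can therefore ask how the geodesic flow behaves on a typical $d$-differential. For $d\leq 2$ the main tool is the ergodic action of $\mathrm{SL}(2,\R)$. For $d\geq3$ the stratum has no such action, and one passes to the canonical cyclic cover $(X,\omega,\tau)$ of $q$. When $q$ is the double of a polygon, $(X,\omega)$ is the unfolding of the billiard table.

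By the work of Eskin, Mirzakhani and Mohammadi \cite{EM,EMM}, many dynamical invariants of $(X,\omega)$ depend only on its $\GL$-orbit closure. Ergodicity does not help to find this closure. The covers form a family of dimension $n-2$, inside a stratum whose dimension is unbounded as $d$ grows.

There is an evident upper bound, which we denote by $\Ncal(\theta)$. If $d$ is odd, $\Ncal(\theta)$ is the component of the stratum of Abelian differentials that contains the covers. If $d$ is even, the involution $\iota=\tau^{d/2}$ negates $\omega$. In that case $\Ncal(\theta)$ is the locus of double covers of the component of the stratum of quadratic differentials that contains $(X/\iota,\omega^2)$. Mirzakhani and Wright \cite{MW2} raised the problem of determining the orbit closure of a typical cover, and hence of deciding when it is $\Ncal(\theta)$.

Call $q$ {\em generic} if its period coordinates are linearly independent over $\overline\Q$. The differentials that are not generic lie locally in a countable union of hyperplanes, so they form a null set for the measure of \cite{Ng}. We prove the following.

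\begin{Theorem}\label{thm:main}
If $n\geq 8$, then the canonical cover of every generic $q\in\strate$ has orbit closure $\Ncal(\theta)$.
\end{Theorem}

The theorem imposes no condition on the denominators or on the sizes of the angles. For billiards it gives

\begin{Corollary}\label{cor:polygon}
Let $P$ be a polygon with $n\geq8$ vertices and angles $\pi\theta_1,\dots,\pi\theta_n$. If the lengths of $n-2$ consecutive sides of $P$ are linearly independent over $\overline\Q$, then the unfolding of $P$ has orbit closure $\Ncal(\theta)$. In particular, this holds for almost every polygon with these angles.
\end{Corollary}

For example, let $N(R)$ count the cylinders of circumference at most $R$ on the unfolding of such a polygon, scaled to have area one. By \cite[Th.~2.12]{EMM}, the averages $\frac1L\int_0^LN(e^t)e^{-2t}\,dt$ converge as $L\to\infty$. Corollary~\ref{cor:polygon} identifies the limit with the Siegel--Veech constant of $\Ncal(\theta)$.

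\begin{Remark}\label{rk:main}\hfill
\begin{itemize}
\item[(i)] Some lower bound on $n$ is necessary. The statement fails for the lattice triangles of Veech \cite{Ve}, and for the quadrilaterals of Eskin, McMullen, Mukamel and Wright \cite{EMMW}.

\item[(ii)] Mirzakhani and Wright \cite{MW2} found infinitely many triangles whose unfoldings have dense orbit. Right-angled billiards, for which $d=2$, are studied in \cite{AEZ}.

\item[(iii)] The closest earlier result is due to Apisa and Aygun \cite{AA}, following work of Aygun \cite{Ay} on prime $d$. They solve the problem for strata of $d$-differentials in positive genus. They also treat polygons for which the angles in some proper subset $S$ add up to $(|S|-1)\pi$. This condition provides flat spheres containing an embedded cylinder. Most angle vectors do not satisfy it, and our proof uses no cylinders.

\item[(iv)] The proof also covers $n=7$, unless exactly two of the $\theta_i$ are at least $2/3$ and these two have coprime denominators. We leave open this case, the cases $n=5,6$, and strata in which some $\theta_i$ is an integer.
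\end{itemize}
\end{Remark}

\subsection{Outline}
Let $\Mcal$ be the orbit closure of a generic cover, and let $T$ be its tangent space. Let $\pp(T)$ be the image of $T$ in absolute cohomology, and let $\kk$ be the field of definition of $\pp(T)$. Theorem~\ref{thm:main} is the combination of two statements.

\subsubsection{The field of definition}
The first one is proved by flat geometry.

\begin{Theorem}\label{thm:arith}
If $n\geq8$, then $\kk=\Q$.
\end{Theorem}

We make one saddle connection on the sphere very short. Its $d$ lifts form a small graph in $X$, which we can deform within $\Mcal$ while the rest of the surface hardly moves. We first shrink one lift to a point. Either this gives $\kk=\Q$ at once, or $\Mcal$ has a deformation that fixes the absolute periods and changes the length of that lift. We use this deformation to align two lifts with the same endpoints, and then shrink the closed curve that they form. This forces $\kk=\Q$.

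The construction needs two lifts with the same endpoints, and enough room in the angles of the graph. We show that for $n\geq8$ both can be arranged after merging some cone points, except in one situation which is handled by intersecting cyclotomic fields. The distinction between degenerations that preserve the rank and those that lower it comes from the work of Apisa and Wright \cite{AW}.

\subsubsection{The tangent space}
The second statement is proved by Hodge theory.

\begin{Theorem}\label{thm:max}
If $n\geq7$ and $\kk=\Q$, then $\Mcal=\Ncal(\theta)$.
\end{Theorem}

A linear equation of $\Mcal$ is represented by a differential $\beta$ with at most simple poles. If $\alpha$ is a holomorphic form tangent to $\Mcal$, then $\alpha\beta/\omega$ represents another equation. This is a relative version of the variational argument of \cite{MW2}. When $\kk=\Q$ it makes a whole space of forms $\alpha\beta/\omega$ exact, and a dimension count shows that there are too few primitives.

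\subsection*{Organization}
Section~\ref{sec:prelim} collects the facts about cyclic covers and orbit closures that we need. In Section~\ref{sec:deg} we construct the degenerations. Theorem~\ref{thm:arith} is proved in Section~\ref{sec:field}, and Theorem~\ref{thm:max} in Section~\ref{sec:hodge}, where we also conclude.

\subsection*{Notation and convention}
We put $\zeta=e^{2\pi i/d}$. A {\em unit} is an invertible element of $\Z/d\Z$, and $\{x\}$ is the fractional part of $x$. The preimage of the cone points in $X$ is denoted by $Z$. All points of $Z$ are marked, including the regular ones, and they are not labelled. Forgetting the regular marked points gives the corresponding statements for unmarked surfaces.

We write $V=H^1(X,Z;\C)$, and $V_j$ for the $\zeta^j$-eigenspace of $\tau^*$ in $V$. The map $\pp:V\to H^1(X;\C)$ is the projection. Orthogonality in $V$ refers to the pullback of the intersection form by $\pp$. The tangent space to $\Ncal(\theta)$ is
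$$
\Vmax=V\quad\text{if $d$ is odd},\qquad \Vmax=\bigoplus_{j\text{ odd}}V_j\quad\text{if $d$ is even}.
$$

\section{Preliminaries}\label{sec:prelim}

\subsection{Cyclic covers}
Choose the coordinate $z$ so that $\infty$ is not a cone point. Then $X$ is the smooth model of the curve
\begin{equation}\label{eq:cover}
y^d=\prod_i(z-z_i)^{d\theta_i}.
\end{equation}
We have $\tau^*y=\zeta y$, and $\omega$ is a constant multiple of $y\,dz/\prod_i(z-z_i)$. The stratum $\strate$ is connected, and the class of $\omega$ in $V_1$ gives local coordinates on it \cite[Sect.~3]{Ng}. By period coordinates we mean the coordinates of this class in a basis of $V_1$ defined over $\Q(\zeta)$.

A meromorphic function or form has {\em character} $j$ if $\tau^*$ multiplies it by $\zeta^j$. Near $z_i$ it can be written as $(z-z_i)^eu(z)$, respectively $(z-z_i)^{e-1}u(z)\,dz$, with $u$ holomorphic and $u(z_i)\neq0$. We call $e\in j\theta_i+\Z$ its {\em exponent} at $z_i$. A form is holomorphic above $z_i$ if and only if $e>0$. It has at most simple poles there if and only if $e\geq0$.

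\begin{Lemma}\label{lm:units}
Let $a$ be a unit.
\begin{itemize}
\item[(a)] The holomorphic forms of character $a$ are the forms $A(z)\prod_i(z-z_i)^{\{a\theta_i\}-1}dz$, where $A$ is a polynomial of degree less than
$$
h_a:=n-1-\sum_i\{a\theta_i\}=\sum_i\{-a\theta_i\}-1.
$$
\item[(b)] The map $\pp$ is injective on $V_a$.
\end{itemize}
\end{Lemma}
\begin{proof}
No $a\theta_i$ is an integer, so holomorphy above $z_i$ means that the exponent is at least $\{a\theta_i\}$. The degree bound expresses holomorphy above $\infty$. This proves (a).

The kernel of $\pp$ consists of the coboundaries of functions on $Z$. Every point of $Z$ has a non-trivial stabilizer in $\langle\tau\rangle$, so a function of character $a$ on $Z$ vanishes. This proves (b); see also \cite[Sect.~4]{Ng}.
\end{proof}

\subsection{Orbit closures}\label{sec:facts}
We use the following results, for strata with marked points. Here $\Mcal$ is an orbit closure and $T$ is the tangent space to one of its branches.

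\begin{itemize}
\item[(O1)] {\em Linearity} \cite{EM,EMM,F2}. The set $\Mcal$ is an algebraic variety. It is the image of a proper immersion, and in period coordinates it is a finite union of linear subspaces defined over $\R$. Consequently, a path that starts on a branch of $\Mcal$, and whose periods stay in the parallel transport of $T$, stays in $\Mcal$.

\item[(O2)] {\em Field of definition} \cite{AEM,Wr}. The space $T$ is defined over a real number field, and $\pp(T)$ is symplectic. The distinct Galois conjugates of $\pp(T)$ are simple, pairwise non-isomorphic local systems, and hence are pairwise orthogonal. Thus if $\sigma\in\Aut(\C)$ and $T^\sigma$ is not orthogonal to $T$, then $\sigma$ fixes $\kk$.

\item[(O3)] {\em Hodge structure} \cite{F1,F2}. The space $\pp(T)$ is the sum of its $(1,0)$ and $(0,1)$ parts. If the absolute class of a holomorphic form lies in $\pp(T)$, then its relative class lies in $T$.

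\item[(O4)] {\em Boundary} \cite{MW1,CW}. Suppose that along a path in $\Mcal$ a graph $\Gamma\subset X$, with vertices in $Z$, shrinks while nothing else degenerates. The limit $(X',Z')$ is obtained by contracting each component of $\Gamma$ to a point, separating the branches at these points, and marking them. It may be disconnected. The space $H^1(X',Z';\C)$ is identified with the space $\Ann(\Gamma)\subset V$ of classes vanishing on every edge of $\Gamma$, compatibly with the intersection forms. Then
$$
T_\Gamma:=T\cap\Ann(\Gamma)
$$
is the tangent space at $X'$ to a branch of an algebraic, $\GL$-invariant, linear subvariety $\Mcal'$.
\end{itemize}

We call $\Mcal'$ a {\em boundary variety} of $\Mcal$. The statement on paths in (O1) holds for $\Mcal'$ as well. A boundary point of $\Mcal'$ is also a boundary point of $\Mcal$, so (O4) can be applied again to $\Mcal'$.

We need the symplecticity in (O2) for disconnected surfaces too. The following argument is in the spirit of \cite{F1}.

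\begin{Lemma}\label{lm:sympl}
If $T'$ is the tangent space to a boundary variety, then $\pp(T')$ is symplectic.
\end{Lemma}
\begin{proof}
Work on a smooth quasi-projective finite cover of the normalization of the variety. By Deligne's theorem \cite[Prop.~1.13]{De}, the variation of Hodge structure $H^1$ decomposes as $\bigoplus A_\nu\otimes B_\nu$. Here the $A_\nu$ are pairwise non-isomorphic irreducible local systems carrying complex variations of Hodge structure, and the $B_\nu$ are constant complex Hodge structures.

The periods of $\omega$ fill an open subset of $T'$. Hence $\pp(T')$ is the smallest local subsystem containing the section $[\omega]$. It has the form $\bigoplus A_\nu\otimes B'_\nu$ with $B'_\nu\subset B_\nu$.

If $A_\nu$ has two Hodge types, then $B_\nu$ has only one. If $A_\nu$ has one Hodge type, normalize it to be $(0,0)$. Then $B'_\nu\subset B_\nu^{1,0}$ by minimality, because $\omega$ is holomorphic. In both cases $B'_\nu$ is a Hodge substructure. So $\pp(T')$ is a real Hodge substructure, and the polarization is non-degenerate on it.
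\end{proof}

\subsection{The orbit closure of a generic cover}
From now on, $\Mcal$ is the orbit closure of the canonical cover $(X,\omega)$ of a generic $q$.

\begin{Lemma}\label{lm:generic}
The variety $\Mcal$ has a single branch at $(X,\omega)$. Its tangent space $T$ is $\tau$-invariant, and $V_1\subset T\subset\Vmax$.
\end{Lemma}
\begin{proof}
The points where $\Mcal$ has several branches form a proper closed invariant subset, which cannot contain $(X,\omega)$. The variety $\Mcal$ is invariant under rotations, and $\tau$ identifies $(X,\zeta\omega)$ with $(X,\omega)$. Hence $\tau^*T=T$.

The subspace $T\cap V_1$ is defined over $\overline\Q$ and contains $[\omega]$, so it equals $V_1$ by genericity.

Finally, let $d$ be even. The closure of the orbit in the space of surfaces equipped with an involution maps finitely onto $\Mcal$. It gives a branch at $(X,\omega)$ on which $\iota$ acts by $-1$. So $T\subset\Vmax$.
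\end{proof}

\section{Degenerations}\label{sec:deg}

\subsection{Merging cone points}
Let $\theta'$ be a vector of $n'$ positive non-integral numbers in $\frac1d\Z$ with sum $n'-2$. Equation \eqref{eq:cover}, with $\theta'$ in place of $\theta$ and with the same $d$, defines a cyclic cover of each flat sphere with cone angles $2\pi\theta'_i$. This cover may be disconnected. We use the notation $\tau$, $\iota$, $V_j$ and $\Vmax$ for it as well.

\begin{Definition}\label{def:hull}
A {\em hull} for $\theta'$ is a branch of $\Mcal$, or of a boundary variety of $\Mcal$, through one of these covers, whose tangent space $T$ is $\tau$-invariant and satisfies $V_1\subset T\subset\Vmax$. The hull is {\em arithmetic} if there is no $\sigma\in\Aut(\C)$ for which $T^\sigma$ is orthogonal to $T$.
\end{Definition}

Since $V_1\subset T$, a hull can be transported along any path of flat spheres with angles $2\pi\theta'_i$. By Lemma~\ref{lm:generic}, $\Mcal$ is a hull for $\theta$. By (O2), if this hull is arithmetic then $\kk=\Q$.

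For a set $C$ of indices, put $\theta_C=1-\sum_{i\in C}(1-\theta_i)$.

\begin{Lemma}\label{lm:merge}
Assume that $\theta_C$ is positive and not an integer. Let $\theta'$ be obtained from $\theta$ by replacing the entries indexed by $C$ with the single entry $\theta_C$. Then there is a hull for $\theta'$ whose arithmeticity implies that of $\Mcal$.
\end{Lemma}
\begin{proof}
Contract the points $z_i$, $i\in C$, towards a common point by a factor $\epsilon\to0$. Their flat diameter is $O(\epsilon^{\theta_C})$, and the spheres converge to a flat sphere with angles $2\pi\theta'_i$.

Let $\Gamma$ be the preimage of a small tree joining these points. It is $\tau$-invariant, so by (O4) the space $T_\Gamma$ defines a hull for $\theta'$. Since $T_\Gamma\subset T$ and $T_\Gamma^\sigma\subset T^\sigma$, the last assertion follows.
\end{proof}

In the rest of this section we fix an arbitrary hull, with tangent space $T$, and we write $\theta$ for its angle vector.

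\subsection{Short saddle connections}\label{sec:short}
We use two families of flat spheres. In each of them one saddle connection $e$ has length $t\to0$, and the rest of the sphere converges. The half-edges of $e$ cut the cone angles at its endpoints into two angles in total. We call these the {\em corners} of $e$.

\begin{itemize}
\item[(A)] Suppose that $\theta_1,\theta_2>1/2$, and let $z_2$ tend to $z_1$. The shortest path between these points is a saddle connection $e$, with corners $2\pi\theta_1$ and $2\pi\theta_2$.

\item[(B)] Suppose that $\{2,\dots,n\}=I\sqcup J$, and that the numbers
$$
\phi_I=\sum_{i\in I}(1-\theta_i)-1,\qquad \phi_J=\sum_{j\in J}(1-\theta_j)-1
$$
are positive. Their sum is $\theta_1-1$. Keep $z_1=1$, multiply the $z_i$, $i\in I$, by $\epsilon^{1/\phi_I}$, and multiply the $z_j$, $j\in J$, by $\epsilon^{-1/\phi_J}$. After rescaling, the spheres converge as $\epsilon\to0$ to a pair of flat spheres with new cone angles $2\pi\phi_I$ and $2\pi\phi_J$. The neck between them is modelled on the metric $|z^{-\phi_I-1}(z-1)^{\theta_1-1}dz|^2$ on $\C^*$. By the Gauss--Bonnet formula, the shortest essential loop in the neck is a saddle connection $e$ from $z_1$ to itself, with corners $\pi+2\pi\phi_I$ and $\pi+2\pi\phi_J$.
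\end{itemize}

In both cases the corners are larger than $\pi$. Let $X_t$ be the cover. The lifts $e_k=\tau^k(e_0)$, $k\in\Z/d\Z$, of the oriented arc $e$ form a ribbon graph $E\subset X_t$. After a rotation, the period of $e_k$ is $t\zeta^k$. Put
$$
W=\{(v(e_k))_k:\ v\in T\}\subset\C^d.
$$
This subspace is defined over $\R$ and contains the vector $(\zeta^k)_k$.

\subsection{Collapsing subgraphs}
We now deform the lifts of $e$ without preserving the symmetry $\tau$.

\begin{Definition}\label{def:config}
A {\em configuration} is a pair $(r,\delta)\in\R_{\geq0}^d\times\R^d$ such that
\begin{itemize}
\item[(i)] the vector $w=(r_ke^{i\delta_k}\zeta^k)_k$ belongs to $W$;
\item[(ii)] $\vartheta+\delta_l-\delta_k\geq\pi$ whenever $e_l$ follows $e_k$ counterclockwise around a vertex of $E$, making an angle $\vartheta$ with it in $X_t$.
\end{itemize}
A configuration is {\em reachable} if it is the endpoint of a path of configurations that starts at $r=(1,\dots,1)$, $\delta=0$, and along which all $r_k$ are positive except possibly at the endpoint. A subgraph $\Gamma\subset E$ is {\em collapsible} if its edges are exactly the $e_k$ with $r_k=0$ in some reachable configuration.
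\end{Definition}

\begin{Lemma}\label{lm:collapse}
If $\Gamma$ is collapsible, then the hull contains a path, with tangent space $T$, along which $\Gamma$ shrinks and nothing else degenerates.
\end{Lemma}
\begin{proof}
Given a configuration with all $r_k>0$, build a non-compact translation surface $B$ as follows. Give the edge $e_k$ the holonomy $tw_k$. Attach a perpendicular half-infinite strip to each side of each edge. At each corner insert an infinite sector of angle $\vartheta+\delta_l-\delta_k-\pi\geq0$.

The terms $\delta_k$ cancel around each vertex and around each face of $E$. So the cone angles of $B$ do not depend on the configuration. Moreover $B$ has one end for each face, and the total angle of the sectors in this end is a positive constant. As $t\to0$, the developing map of each end is $O(t)$-close to that of a fixed cone. This estimate is uniform along a given path of configurations, endpoint included.

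Choose a corner in each face, and a fixed, sufficiently fine, finite set of directions in the corresponding cone. Cut the end along the closed polygonal line whose vertices develop at distance $1$ from the chosen corner in these directions. We obtain a compact piece $B_1\subset B$. The holonomies of its boundary sides do not depend on $w$, except for one side in each end, which is corrected by the period of the face.

Rescale the spheres so that, in their limit, the discs of radius $3$ around the new cone points are embedded, disjoint, and free of other cone points. For small $t$, the piece $B_1$ of the initial configuration is then isometric to a neighborhood of $E$ in $X_t$. Triangulate its complement $Y_t$, using the points of $Z$ and the vertices of $\partial B_1$, so that the triangles converge to non-degenerate triangles as $t\to0$.

Choose a linear right inverse $w\mapsto v(w)$ of the map $T\to W$, and let $w(s)$, $0\leq s\leq1$, be the vectors of the given path. Add the class $t\,v(w(s)-w(0))$ to the periods of $X_t$, keeping the vectors from the chosen corners to the vertices of $\partial B_1$ unchanged. Every edge of $Y_t$ changes by $O(t)$. So for a fixed small $t$, the triangles of $Y_t$ stay non-degenerate for all $s\in[0,1]$. By construction, the boundary of the deformed $Y_t$ matches the boundary of the piece $B_1$ associated with $w(s)$.

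Gluing the two gives a continuous path in the stratum, for $0\leq s<1$, whose periods lie in $T$. By (O1) it stays in the hull. As $s\to1$, the strips along the edges of $\Gamma$ become rays, and all other parts converge.
\end{proof}

\begin{Lemma}\label{lm:flatten}
If $w$ is the vector of a reachable configuration with all $r_k>0$, then the edges $e_k$ with $\im w_k=0$ form a collapsible subgraph.
\end{Lemma}
\begin{proof}
Apply the maps $x+iy\mapsto(1-s)x+iy$, $0\leq s<1$, to all coordinates of $w$. They preserve $W$, because $W$ is defined over $\R$. They act on arguments by increasing homeomorphisms of $\R$ that commute with translation by $\pi$. So an angle that is at least $\pi$ remains at least $\pi$. As $s\to1$ the arguments converge, and the lengths tend to $|\im w_k|$.
\end{proof}

\subsection{Degenerations that lower the rank}

\begin{Lemma}\label{lm:rankone}
Let $\Gamma$ be collapsible, and suppose that $\pp(T_\Gamma)$ is a hyperplane in $\pp(T)$. Then the restrictions of the elements of $T$ to $H_1(\Gamma;\Q)$ are the multiples of a single non-zero real linear form $f$. If $\sigma\in\Aut(\C)$ fixes all ratios of non-zero values of $f$, then $T^\sigma$ is not orthogonal to $T$.
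\end{Lemma}
\begin{proof}
Since $\pp(T)$ is symplectic, the radical of the hyperplane $\pp(T_\Gamma)$ is a line. Let $v\in T_\Gamma$ be such that $\pp(v)$ spans it.

By Lemma~\ref{lm:collapse} and (O4), $T_\Gamma$ is tangent to a boundary variety at a surface $(X',Z')$. The class $v$ is orthogonal to $T_\Gamma$, so by Lemma~\ref{lm:sympl} its image in $H^1(X';\C)$ is zero. Thus $v$ is the coboundary of a function on $Z'$. It follows that $\pp(v)$ is Poincar\'e dual to a linear combination of the boundary curves of a neighborhood of $\Gamma$. Hence it is dual to some $\gamma\in H_1(\Gamma;\C)$.

The hyperplane $\pp(T_\Gamma)$ vanishes on $H_1(\Gamma;\Q)$, so the restriction of $T$ to this space has dimension at most one. As $v$ is not orthogonal to $T$, the restriction is a line $\C f$ with $f(\gamma)\neq0$. We can take $f$ real, since $T$ is defined over $\R$.

If $\sigma$ fixes the ratios, then the restriction of $T^\sigma$ is the same line $\C f$. So some element of $T^\sigma$ is non-zero on $\gamma$, and therefore is not orthogonal to $v$.
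\end{proof}

\section{The field of definition}\label{sec:field}

\subsection{Endpoints with a common denominator}

\begin{Proposition}\label{prop:common}
Consider a hull, and a saddle connection $e$ of type {\rm(A)} or {\rm(B)}. Let $m\geq2$ be an integer that divides the denominator of $\theta_i$ for each endpoint $z_i$ of $e$. If $m$ is odd, assume that both corners of $e$ are at least $\pi+\pi/m$. Then the hull is arithmetic.
\end{Proposition}
\begin{proof}
The automorphism $\tau^{d/m}$ fixes every vertex of $E$. If $d$ is even, then $v(e_{k+d/2})=-v(e_k)$ for all $v\in T$, because $T\subset\Vmax$.

\medskip
{\em Step 1: shrinking one edge.}
By Lemma~\ref{lm:flatten}, applied to $w=(\zeta^k)_k$, the graph $\Gamma_0$ is collapsible, where $\Gamma_0=\{e_0\}$ if $d$ is odd and $\Gamma_0=\{e_0,e_{d/2}\}$ if $d$ is even. The space $T_{\Gamma_0}$ is the hyperplane $\{v(e_0)=0\}$ of $T$.

Suppose that $\pp(T_{\Gamma_0})\neq\pp(T)$. As a linear form on $T$, every cycle in $\Gamma_0$ is an integer multiple of $e_0$. So the ratios in Lemma~\ref{lm:rankone} are rational, and we are done.

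We may therefore assume that $\pp(T_{\Gamma_0})=\pp(T)$. Then there is $u\in T\cap\ker\pp$ with $u(e_0)\neq0$. Since $T\cap\ker\pp$ is $\tau$-invariant, we can take $u$ in some $V_j$ and normalize it so that
$$
u(e_k)=\chi_k:=\zeta^{jk}.
$$
The class $u$ is a coboundary, so it takes equal values on oriented edges with the same endpoints. Hence $\chi_{k+d/m}=\chi_k$. If $m$ were even, this would contradict $u(e_{d/2})=-u(e_0)$. So $m$ is odd.

\medskip
{\em Step 2: aligning two edges.}
Put
$$
\lambda=e^{i\pi/2m},\qquad h=\sin\frac{\pi}{2m},\qquad l=\frac{m-1}{2}\cdot\frac dm .
$$
Then $\lambda\zeta^l=-\bar\lambda$ and $\chi_l=1$, and the edges $e_0$ and $e_l$ have the same endpoints.

Let $b_k=\re\chi_k+\epsilon\im\chi_k$. For small $\epsilon>0$ we have $|b_k|\leq1$ for all $k$. Indeed, either $\chi_k=\pm1$ or $|\re\chi_k|<1$. The real vector $(b_k)_k$ lies in $W$.

Rotate the initial configuration by $\lambda$, and then follow the path
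$$
w_k(s)=\lambda\zeta^k-i\,s\,h\,b_k,\qquad 0\leq s\leq1 .
$$
We have $|w_k(s)-\lambda\zeta^k|\leq h$, so along this path each edge turns by at most $\pi/2m$. Each corner therefore changes by at most $\pi/m$, and stays at least $\pi$. So $w(1)$ is reachable. By Lemma~\ref{lm:flatten}, the edges $e_k$ with
\begin{equation}\label{eq:horizontal}
\im(\lambda\zeta^k)=h\,b_k
\end{equation}
form a collapsible graph $\Gamma$.

Equation \eqref{eq:horizontal} holds for $k=0$ and $k=l$. Conversely, for all but finitely many $\epsilon$ it implies $\im\chi_k=0$. Then $\im(\lambda\zeta^k)=\pm h$, so $\zeta^k\in\{\pm1,\pm\zeta^l\}$. Thus $\Gamma$ contains $e_0$ and $e_l$, and its only other possible edges are their images under $\iota$.

\medskip
{\em Step 3: shrinking the resulting cycle.}
The cycle $c=e_0-e_l$ has period $t(1-\zeta^l)\neq0$. If $v\in T$ and $v(c)=0$, then $v-v(e_0)u$ lies in $T_\Gamma$. So $\pp(T_\Gamma)$ is the hyperplane of $\pp(T)$ defined by $c$.

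As a linear form on $T$, any cycle in $\Gamma$ equals $xe_0+ye_l$ for some integers $x,y$. It vanishes on $u$, so $x+y=0$, and the form is a multiple of $c$. The ratios in Lemma~\ref{lm:rankone} are again rational, and the hull is arithmetic.
\end{proof}

\subsection{Endpoints with coprime denominators}

\begin{Proposition}\label{prop:coprime}
If $\theta_1,\theta_2,\theta_3>1/2$ and $d_1,d_2,d_3$ are pairwise coprime, then $\kk=\Q$.
\end{Proposition}
\begin{proof}
We use the hull $\Mcal$ and the saddle connection of type (A) from $z_1$ to $z_2$. Put $a_i=d\theta_i$ and $D=d_1d_2$. The edges $e_k$ and $e_{k'}$ have the same endpoint above $z_i$ if and only if $k-k'$ is a multiple of $a_i$ in $\Z/d\Z$. So the components of $E$ correspond to the cosets of the subgroup of order $D$. The cycle
$$
e_0-e_{a_1}+e_{a_1+a_2}-e_{a_2}
$$
has period $t(1-\zeta^{a_1})(1-\zeta^{a_2})\neq0$. Hence $\pp(T_E)\neq\pp(T)$.

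Rotate the initial configuration so that no edge is horizontal, and flatten it as in the proof of Lemma~\ref{lm:flatten}. We reach a configuration $(r,\delta)$ in which all edges are vertical and have positive length. Keep $\delta$ fixed. The admissible vectors $r$ then form a pointed polyhedral cone, which is identified with a cone with non-empty interior in the real part of $W$.

The zero set of every face of this cone is collapsible. A complete flag of faces therefore gives collapsible graphs
$$
\varnothing=\Gamma_0\subset\Gamma_1\subset\dots\subset\Gamma_N=E
$$
such that $T_{\Gamma_\nu}$ has codimension $\nu$ in $T$. Let $\Gamma$ be the first of them for which $\pp(T_\Gamma)\neq\pp(T)$. Lemma~\ref{lm:rankone} applies to $\Gamma$.

Since $T$ is $\tau$-invariant, the form $f$ is proportional to the restriction of some $v\in T\cap V_j$. We have $v(e_k)=\zeta^{jk}v(e_0)$. So the ratio of two non-zero values of $f$ on connected cycles has the form $\eta x$, where $\eta$ is a root of unity and $x\in\Q(e^{2\pi i/D})$. This ratio is real, so $\eta^2=\bar x/x\in\Q(e^{2\pi i/D})$. Hence $\eta^{4D}=1$.

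Connected cycles span $H_1(\Gamma;\Q)$, so all the ratios lie in $\Q(e^{2\pi i/4D})$. By Lemma~\ref{lm:rankone} and (O2), we get $\kk\subset\Q(e^{2\pi i/4d_1d_2})$.

The same argument applies to the pairs $(z_1,z_3)$ and $(z_2,z_3)$. Since $\gcd(4d_1d_2,4d_1d_3,4d_2d_3)=4$, we obtain $\kk\subset\Q(i)$. As $\kk$ is real, $\kk=\Q$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:arith}}
\begin{proof}
Call an index $i$ {\em large} if $\theta_i\geq2/3$, and {\em small} otherwise. A corner of at least $4\pi/3$ satisfies the hypothesis of Proposition~\ref{prop:common} for every $m$.

If two large indices have denominators with a common factor, we apply that proposition to the saddle connection of type (A) between them. So we may assume that the large indices have pairwise coprime denominators. If there are three or more of them, we apply Proposition~\ref{prop:coprime}.

It remains to treat the case where there are at most two large indices, and hence $s\geq6$ small ones. Put $\mu_i=1-\theta_i$, and number the small indices so that
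$$
\mu_1\geq\dots\geq\mu_s>1/3 .
$$
The sum of all the $\mu_i$ is $2$, so the set $H$ of large indices is not empty. We have
$$
\theta_H=\mu_1+\dots+\mu_s-1>1 .
$$
The denominator of $\theta_H$ is the product of the $d_i$, $i\in H$. In particular $\theta_H$ is not an integer.

\medskip
{\em Case 1: $\mu_2+\mu_4+\mu_6\geq7/6$.}
Merge the points of $H$ by Lemma~\ref{lm:merge}. Let $I=\{1,3,5\}$, and let $J$ be the set of the other small indices. Then $\phi_I,\phi_J\geq1/6$. So there is a saddle connection of type (B) at the merged point, with both corners at least $4\pi/3$. Proposition~\ref{prop:common} applies, with $m$ the denominator of $\theta_H$.

\medskip
{\em Case 2: $\mu_2+\mu_4+\mu_6<7/6$.}
Then $\mu_6<7/18$, so $3/5<\theta_6<2/3$. In particular $d_6\neq1,3$. Hence $d_6$ has a divisor $m$ that is equal to $2$, to $9$, or to a prime at least $5$.

If $m$ divides the denominator of $\theta_H$, put $C=H$. Otherwise, since $m$ is a prime power and $\theta_H+\theta_1+\dots+\theta_s$ is an integer, $m$ divides $d_j$ for some small index $j\neq6$. In this case put $C=H\cup\{j\}$.

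In both cases $m$ divides the denominator of $\theta_C$. Moreover $\theta_C+1$ is a sum of at least five of the numbers $\mu_1,\dots,\mu_s$, so $\theta_C>2/3$.

Merge the points of $C$ by Lemma~\ref{lm:merge}, and consider the saddle connection of type (A) from the merged point to $z_6$. Its corners exceed $6\pi/5$, which is at least $\pi+\pi/m$ when $m$ is odd. So Proposition~\ref{prop:common} applies.

\medskip
In each of the two cases $\Mcal$ is arithmetic, and therefore $\kk=\Q$.
\end{proof}

The hypothesis $n\geq8$ was used only to ensure that $s\geq6$. Together with Theorem~\ref{thm:max}, this justifies Remark~\ref{rk:main}(iv).

\section{The tangent space}\label{sec:hodge}

\subsection{Equations of the orbit closure}
We return to the generic cover $(X,\omega)$ and to the tangent space $T$ of $\Mcal$. There is a perfect pairing between $V$ and $H^1(X\setminus Z;\C)$. It is given by $\int_Xv\wedge\eta$, where the closed form $v$ is chosen to vanish near $Z$. Let $T^0\subset H^1(X\setminus Z;\C)$ be the annihilator of $T$.

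A {\em logarithmic form} is a meromorphic form with at most simple poles, all in $Z$. If $\beta$ is logarithmic, its pairing with the relative class of any smooth closed form $v$ is still the convergent integral $\int_Xv\wedge\beta$. This follows from Stokes' formula, since a local primitive of $v$ that vanishes at a point of $Z$ contributes no boundary term there.

\begin{Lemma}\label{lm:log}
The space $T^0$ is spanned by the logarithmic forms that it contains, together with their conjugates.
\end{Lemma}
\begin{proof}
Let $F\subset V$ be the space of classes of holomorphic forms. The logarithmic forms annihilate $F$, and by dimension they make up its whole annihilator. So the span in the statement is the annihilator of $(T+F)\cap(T+\bar F)$. We must show that this intersection is $T$.

Suppose that $\alpha\in F$ lies in $T+\bar F$. Then $\alpha-\bar\alpha'\in T$ for some $\alpha'\in F$. By (O3), we have $\pp(\alpha)\in\pp(T)$, and therefore $\alpha\in T$.
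\end{proof}

\begin{Lemma}\label{lm:product}
Let $\alpha$ be a holomorphic form with class in $T$, and let $\beta$ be a logarithmic form with class in $T^0$. Then the class of the meromorphic form $\alpha\beta/\omega$ lies in $T^0$.
\end{Lemma}
\begin{proof}
Represent an element of $T$ by a closed form $v$ that vanishes near $Z$. For small real $s$, the form $\omega_s=\omega+sv$ defines a translation surface $X_s\in\Mcal$ on the same smooth surface.

By (O3), the holomorphic forms with class in $T$ make up a vector bundle over $\Mcal$. So $\alpha$ extends to a smooth family $\alpha_s$ of holomorphic forms on $X_s$ with classes in $T$. Thus
$$
\int_X\alpha_s\wedge\beta=0\qquad\text{for all } s.
$$
Away from $Z$, write $\alpha_s=g_s\omega_s$. The derivative of $\alpha_s$ at $s=0$ is $\dot g\,\omega+g_0v$. Since $\omega\wedge\beta=0$ and $g_0=\alpha/\omega$, differentiating the identity gives $\int_Xv\wedge(\alpha\beta/\omega)=0$.
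\end{proof}

\subsection{A choice of characters}

\begin{Lemma}\label{lm:zerosum}
Let $n\geq7$. Let $b\in\Z/d\Z$, with $b$ odd if $d$ is even. Then there is a unit $a$ such that $a+b-1$ is a unit and $h_a\geq1$. If $d$ is odd, we can also require that $h_a\geq2$.
\end{Lemma}
\begin{proof}
Let $U$ be the set of $a$ such that both $a$ and $a+b-1$ are units. Put $N=3$ if $d$ is odd, and $N=6$ if $d$ is even. We claim that there are $a_1,\dots,a_N\in U$, not necessarily distinct, with sum zero.

Membership in $U$ depends only on the residues modulo the primes $p$ that divide $d$. So, by the Chinese remainder theorem, it suffices to solve the problem modulo each such $p$. We can then correct $a_N$ by a multiple of the product of these primes.

Modulo $p$, the allowed residues are those different from $0$ and $1-b$. For $p=2$ and $p=3$ there is at least one allowed residue, and we repeat it $N$ times. For $p\geq5$ there are at least $p-2$ allowed residues. By the Cauchy--Davenport theorem every residue is a sum of three of them, hence also of six. This proves the claim.

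For each $i$, the sum $\sum_{\nu=1}^N\{-a_\nu\theta_i\}$ is a positive integer. Summing over $i$ and using Lemma~\ref{lm:units}, we get
$$
\sum_{\nu=1}^N(h_{a_\nu}+1)\geq n .
$$
So some $a\in U$ has $h_a\geq n/N-1$. This bound is positive for $N=6$, and larger than $1$ for $N=3$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:max}}
\begin{proof}
The space $\pp(T)$ is defined over $\Q$ and contains $\pp(V_1)$. So it contains $\pp(V_a)$ for every unit $a$. Since $T$ is $\tau$-invariant, Lemma~\ref{lm:units}(b) gives
\begin{equation}\label{eq:units}
V_a\subset T\qquad\text{for every unit } a .
\end{equation}

Suppose that $T\neq\Vmax$. By Lemma~\ref{lm:log} and $\tau$-invariance, $T^0$ contains a non-zero logarithmic form $\beta$ of some character $b$, where $b$ is odd if $d$ is even. Choose $a$ as in Lemma~\ref{lm:zerosum}, and put $c=a+b-1$.

Let $\alpha$ be a holomorphic form of character $a$. Its class lies in $T$ by \eqref{eq:units}. By Lemma~\ref{lm:product}, the form $\alpha\beta/\omega$ annihilates $T$, and in particular $V_{-c}$. This form has character $c$, so it is exact on $X\setminus Z$. Thus
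$$
\alpha\beta/\omega=dG
$$
for a unique meromorphic function $G$ of character $c$, with poles only in $Z$.

The exponent of $\alpha\beta/\omega$ at $z_i$ is at least
$$
\varepsilon_i=\{a\theta_i\}+\{b\theta_i\}-\theta_i .
$$
Because $c\theta_i$ is not an integer, $G$ and $dG$ have the same exponent. Hence $G$ belongs to the space
$$
\Acal=\Big\{B(z)\prod_i(z-z_i)^{\varepsilon_i}\ :\ B\text{ a polynomial},\ \deg B\leq-\sum_i\varepsilon_i\Big\}.
$$
By the formula for $h_a$, and since $\sum_i\theta_i=n-2$,
$$
1-\sum_i\varepsilon_i=h_a-\sum_i\{b\theta_i\}.
$$
The linear map $\alpha\mapsto G$ is injective, and $h_a\geq1$. So $\dim\Acal\geq h_a$, which forces $\{b\theta_i\}=0$ for all $i$. In other words, $b=0$.

It remains to exclude the case $b=0$. In this case $d$ is odd and $h_a\geq2$, and $\beta$ is a logarithmic form on the sphere. By Lemma~\ref{lm:units}(a), $\Acal$ is exactly the space of the functions $\alpha/\omega$. The map $\alpha\mapsto G$ is bijective by dimension. Therefore
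\begin{equation}\label{eq:stable}
dG/\beta\in\Acal\qquad\text{for every } G\in\Acal .
\end{equation}
Apply this to a function $G$ whose exponent at $z_i$ is exactly $\varepsilon_i$. If $\beta$ were holomorphic at $z_i$, then $dG/\beta$ would have exponent at most $\varepsilon_i-1$, contrary to \eqref{eq:stable}. So $\beta$ has a simple pole at each of the $n$ points $z_i$.

It follows that $\beta$ vanishes at some other point $x$ of the sphere. Since $h_a\geq2$, some $G\in\Acal$ has a simple zero at $x$. Then $dG/\beta$ has a pole at $x$, which again contradicts \eqref{eq:stable}.

Thus $T=\Vmax$. The variety $\Ncal(\theta)$ is irreducible, contains $\Mcal$, and has the same dimension. So the two are equal.
\end{proof}

\subsection*{Proof of Theorem~\ref{thm:main} and of Corollary~\ref{cor:polygon}}
\begin{proof}
Theorem~\ref{thm:main} follows from Theorems~\ref{thm:arith} and~\ref{thm:max}.

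For the corollary, consider the double of $P$. It is a union of two polygonal cells, and its canonical cover is the unfolding of $P$. Lift one cell to $X$, and let $s_1,\dots,s_n$ be the sides of the lift. A class $v\in V_1$ is determined by the numbers $v(s_i)$, subject to the two relations
$$
\sum_iv(s_i)=0,\qquad\sum_i\rho_i\,v(s_i)=0
$$
coming from the two cells. Here the $\rho_i$ are roots of unity. The ratio of two consecutive ones is $e^{\pm2\pi i\theta_j}\neq1$, where $\pi\theta_j$ is the angle between the corresponding sides.

So any two consecutive sides can be eliminated, and the other $n-2$ give period coordinates. The period of $s_i$ is its length times a root of unity, up to a common factor. Hence the double of $P$ is generic, and Theorem~\ref{thm:main} applies.

Finally, these $n-2$ lengths identify the set of polygons with the given angles with an open subset of $\R^{n-2}$. The linear relations over $\overline\Q$ remove only a null set from it.
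\end{proof}

\end{document}
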